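\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{qst}{Question}

\title{Surface Subgroups of Uniform Lattices\\ in Split Real Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every uniform lattice in a split real simple Lie group of rank at
least three, such as $SL(n,\R)$ with $n\ge4$, contains a Zariski dense closed
surface group of genus two. The surface is the double of a one-holed torus,
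twisted along a closed flat. We give a criterion, in terms of the weights of a
representation, for such a double to be faithful, and we verify it for each
root system. Among split simple groups, this leaves the surface subgroup
problem for uniform lattices open only for $SL(3,\R)$.
\end{abstract}

\section{Introduction}

A basic question about a uniform lattice in a semisimple Lie group is whether it
contains the fundamental group of a closed orientable surface $\Sigma_g$ of
genus $g\ge2$. Kahn and Markovic \cite{KM} proved that the answer is yes in
$PSL(2,\mathbb C)$. Hamenst\"adt \cite{Ham} and Kahn and Rao \cite{KR} treated
the other groups of rank one. Kahn, Labourie and Mozes \cite{KLM} treated many
groups of higher rank, including all complex groups. Their theorem needs a
``flip'' assumption, which is used to match pairs of pants across a closed
geodesic. This assumption fails for split real groups, and there the question
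has remained open, even for $SL(n,\R)$.

The known results in the split case are arithmetic; see for instance
\cite{LRT} and \cite{Aud}. The closest to ours is due to Audibert \cite{Aud},
who bends arithmetic Fuchsian groups. He finds Zariski dense surface groups in
every uniform lattice of $Sp(2m,\R)$, of $G_2$, and of $SO(m+1,m)$ for
$m\equiv1,2 \pmod 4$, and in infinitely many commensurability classes of uniform
lattices of $SL(n,\R)$. Many lattices, however, have no Fuchsian group to bend.
Take an order in a division algebra of prime degree $p\ge5$ over $\mathbb Q$.
Its units of norm one form a uniform lattice in $SL(p,\R)$ in which every
subgroup is virtually abelian or Zariski dense. To our knowledge, no surface
subgroup of such a lattice was known.

Our main result covers all uniform lattices once the rank is at least three.

\begin{thm}\label{main}
Let $G$ be a connected linear simple Lie group, split over $\R$ and of rank at
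least three, and let $\Gamma$ be a uniform lattice in $G$. For every $g\ge2$,
the lattice $\Gamma$ contains infinitely many conjugacy classes of Zariski dense
subgroups isomorphic to $\pi_1(\Sigma_g)$.
\end{thm}

In particular, genus two occurs in every finite index subgroup of $\Gamma$. The
pants constructions give no such bound. Long and Reid \cite{LR} had found
special sequences of lattices with growing systole which contain surface groups
of a fixed genus.

We obtain the surfaces inside the group
\[
K=\langle\, x,y,b \mid [[x,y],b]=1\,\rangle ,
\]
in which $x$, $y$, $bxb\inv$ and $byb\inv$ generate a copy of $\pi_1(\Sigma_2)$.

\begin{thm}\label{embed}
For $G$ and $\Gamma$ as in Theorem \ref{main}, there is an injective
homomorphism $K\to\Gamma$ under which $\langle x,y\rangle$ has Zariski dense
image.
\end{thm}

Audibert's theorem covers $Sp(4,\R)$ and $G_2$, and rank one is trivial, so we
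get the following.

\begin{cor}
Let $G$ be a connected linear split real simple Lie group which is not locally
isomorphic to $SL(3,\R)$. Then every uniform lattice in $G$ contains a Zariski
dense closed hyperbolic surface group.
\end{cor}

The method also applies to irreducible lattices in products.

\begin{thm}\label{products}
Let $G$ be as in Theorem \ref{main}, with trivial center, and let $H$ be a
locally compact group. A uniform lattice in $G\times H$ with dense projection to
$G$ contains $K$, and hence contains $\pi_1(\Sigma_g)$ for every $g\ge2$.
\end{thm}

The key idea comes from Wang \cite{Wang}, who embedded right-angled Artin groups
in higher rank Lie groups and in $SL(5,\Z)$. He plays ping-pong with whole
copies of $\Z^2$ acting on flats. He follows the dynamics in each direction of a
plane in the flat, treats the finitely many singular directions separately, and
then passes to high powers. His generators have non-abelian centralizers, so
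they do not exist in the division algebra lattices above. We apply his scheme
instead to the closed flat through a commutator $[x,y]$. The difficulty is again
in the singular directions, where two leading terms of a matrix product have the
same size and may cancel. We choose the plane so that these terms always have
the same sign.

Two other ingredients are borrowed. Twisting a double by a centralizing element
goes back to Baumslag \cite{Bau} and Shalen \cite{Sha}; see \cite{CLR} for a
geometric version along cusps, and \cite{TT,DGK} for recent combination theorems
for linear groups. The sign pattern of our one-holed torus is that of the
positive representations of Lusztig \cite{Lus} and Fock and Goncharov \cite{FG},
whose Schottky description is due to Burelle and Treib \cite{BT}. We prove
directly the positivity that we need.

After the preliminaries, Section \ref{crit} shows that $K$ embeds in every
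uniform lattice if the weights of some representation have a suitable planar
projection. Section \ref{pairs} finds such projections, and Section \ref{lat}
deduces the theorems above.

\section{Preliminaries}

\subsection{Split Groups and Their Flats}

Let $\g$ be a split real simple Lie algebra with Chevalley generators
$e_i,f_i,h_i$. Let $\fa$ be the span of the $h_i$, let $\fa^+$ be the open
positive chamber, and let $W$ be the Weyl group, with longest element $w_0$.
Until Section \ref{lat}, $G$ is the connected Lie group with Lie algebra $\g$
and trivial center.

Put $A=\exp\fa$. The centralizer of any element of $\exp\fa^+$ is $MA$, where
$M$ is a finite group. Let $N^+$ and $N^-$ be the unipotent subgroups generated
by the $e_i$ and by the $f_i$. Multiplication is a diffeomorphism from
$N^-\times MA\times N^+$ onto an open subset of $G$; we call this the Gauss
decomposition. The flag manifold is $G/MAN^+$, with base point $o$.

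Let $\rho^\vee\in\fa$ take the value $1$ on every simple root. Then
$2\rho^\vee=\sum r_ih_i$ with all $r_i>0$. The elements $e=\sum e_i$,
$2\rho^\vee$ and $f=\sum r_if_i$ span the principal $\mathfrak{sl}_2$, and we
regard $PSL(2,\R)$ as a subgroup of $G$ in this way. It contains
\[
U=\exp e=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
L=\exp f=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad
R=\frac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix},\quad J=R^2 .
\]
Note that $R^4=J^2=1$ in $G$. Conjugation by $J$ acts on $\fa$ as $w_0$ and
exchanges $N^+$ with $N^-$. The map $g\mapsto(go,gJo)$ identifies $G/MA$ with
the open set of pairs of opposite flags. We write $g^*=Jg\inv J$. This is an
involutive anti-automorphism which preserves $A$, exchanges $N^+$ with $N^-$,
and is the transpose on $PSL(2,\R)$.

We use two classical facts. The first says that closed maximal flats are dense.

\begin{thm}[Mostow {\cite[Lemma 8.3]{Mos}}]\label{mostow}
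If $\Gamma$ is a uniform lattice in $G$, then the elements $g$ for which
$g\inv\Gamma g\cap A$ is a lattice in $A$ are dense in $G$.
\end{thm}

\begin{thm}[Selberg \cite{Sel}]\label{selberg}
If $\Gamma$ is a uniform lattice in a locally compact group and $c\in\Gamma$,
then the centralizer of $c$ in $\Gamma$ is cocompact in its centralizer in the
ambient group.
\end{thm}

\subsection{Positive Modules}

A matrix or vector is called \emph{positive} if all its entries are positive,
and \emph{non-negative} if all its entries are non-negative.

\begin{defn}
A \emph{positive module} is a finite-dimensional real $\g$-module $V$, with a
basis of weight vectors, such that:
\begin{itemize}
\item[(i)] every $e_i$ and $f_i$ has a non-negative matrix;
\item[(ii)] the first basis vector $v_\omega$ has weight $\omega\ne0$, and the
weight of each other basis vector is $\omega$ minus a non-empty sum of simple
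roots;
\item[(iii)] the first column of $\exp f$ and the first row of $\exp e$ are
positive.
\end{itemize}
The \emph{depth} of a weight $\mu$ is the height of $\omega-\mu$. We let $O$ be
the set of weights of even depth in the orbit $W\omega$.
\end{defn}

If $V$ is irreducible and non-trivial, then (ii) and (iii) follow from (i).
Indeed, monomials in the $f_i$ applied to $v_\omega$ span $V$, and every non-zero
vector is sent to a non-zero multiple of $v_\omega$ by some monomial in the $e_i$.

Weights in $W\omega$ have multiplicity one, so we also use them to index basis
vectors. An element of $G$ acts on $V$ by a matrix which is defined up to sign.
On $A$ and $N^\pm$ we take the sign given by the exponential. Let $\T\subset G$
be the set of elements whose matrix is positive up to sign. This is an open
semigroup.

\begin{lemma}\label{pos}
Let $V$ be a positive module.
\begin{itemize}
\item[(a)] There is a neighborhood $\cU$ of $U$ in $N^+$ such that the set
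$\cS=A\,\cU^*A\,\cU A$ lies in $\T$. Moreover $\cS^*=\cS$.
\item[(b)] Every element of $PSL(2,\R)$ with a positive $2\times2$ matrix lies
in $\T$.
\item[(c)] Each row of $J$ indexed by a weight in $O$ has exactly one non-zero
entry, and these entries all have the same sign.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Every monomial in the $e_i$ occurs in the series $\exp e$ with positive
coefficient. By (i), an entry which vanishes for $U$ vanishes for all these
monomials, and hence on all of $N^+$. So the elements of $N^+$ close to $U$ are
non-negative, with positive first row. In the same way, the elements of $N^-$
close to $L=U^*$ are non-negative, with positive first column. A matrix of the
second kind, times a positive diagonal matrix, times a matrix of the first kind,
is positive. The equality $\cS^*=\cS$ is immediate.

(b) Such an element lies in $ALAUA$.

(c) The element $J$ carries the weight space of $w_0\mu$ onto that of $\mu$, and
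for $\mu\in O$ both are lines. In $PSL(2,\R)$ we have $JL=L\inv U$, so
$J(Lv_\omega)=\pm L\inv v_\omega$. The vector $Lv_\omega$ is positive, while the
coordinates of $L\inv v_\omega$ of depth $k$ have sign $(-1)^k$. Now compare
the coordinates indexed by $O$.
\end{proof}

\section{Faithful Doubles}\label{crit}

\begin{defn}
A pair $(\lambda,\beta)\in\fa\times\fa$ is \emph{admissible} for a positive
module $V$ if, for every $(s,t)\ne(0,0)$, every weight $\mu$ of $V$ which
maximizes $\mu(s\lambda+t\beta)$ belongs to $O$.
\end{defn}

Geometrically, we plot each weight $\mu$ at the point
$(\mu(\lambda),\mu(\beta))$, and we ask that only weights from $O$ land on the
boundary of the convex hull. Some weight has depth one, so not all weights are
in $O$. By compactness of the circle, admissibility is equivalent to the
existence of $\kappa>0$ such that
\begin{equation}\label{gap}
\max_{\mu\in O}\mu(s\lambda+t\beta)-\max_{\mu\notin O}\mu(s\lambda+t\beta)
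\ \ge\ \kappa\sqrt{s^2+t^2}\qquad\text{for all } s,t .
\end{equation}
It is therefore an open condition. It is unchanged when $\lambda$ or $\beta$ is
multiplied by a positive number.

\begin{thm}\label{criterion}
Suppose that some positive module $V$ has an admissible pair $(\lambda,\beta)$
with $\lambda\in\fa^+$ and $-w_0\lambda=\lambda$. Then for every uniform lattice
$\Gamma$ in $G$ there is an injective homomorphism $K\to\Gamma$ under which
$\langle x,y\rangle$ has Zariski dense image.
\end{thm}

We will choose $x$ and $y$ with axes close to two crossing lines in the
hyperbolic plane of $PSL(2,\R)$. We then show that, in an eigenbasis of
$c=[x,y]$, each word in $x$ and $y$ other than a power of $c$ has an
$O\times O$ block of constant sign. Finally, $b$ will be a high power of an
element in the flat of $c$, chosen so that each $c^pb^q$ with $q\ne0$ nearly
annihilates the coordinates outside $O$.

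The objects in the next three lemmas depend on an index which tends to infinity.
We suppress this index, and ``eventually'' means for all its large values.

\begin{lemma}\label{gens}
There is a sequence of pairs $x_0,x_1\in\Gamma$, each generating a Zariski dense
subgroup, such that
\[
x_j=X_j\exp(t_j\lambda_j)X_j\inv,\qquad X_j\to R^j,\quad \lambda_j\to\lambda,
\quad t_j\to+\infty .
\]
\end{lemma}

\begin{proof}
The pairs which generate the Lie algebra $\g$ form a Zariski open subset of
$\g\times\g$, and it is non-empty \cite{Kur}. Since $\g$ is split, the map
$(X,\zeta)\mapsto\Ad(X)\zeta$ is a submersion from $G\times\fa^+$ to $\g$. Hence
every neighborhood of $(1,\lambda,R,\lambda)$ contains a non-empty open set of
quadruples $(X_0,\lambda_0,X_1,\lambda_1)$ for which the two elements
$Z_j=\Ad(X_j)\lambda_j$ generate $\g$.

The rays through the points of a lattice in $\fa$ are dense. By Theorem
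\ref{mostow}, we can therefore choose the quadruple so that
$\exp(t_jZ_j)\in\Gamma$ for arbitrarily large $t_j$. Since
$\operatorname{ad}Z_j$ is diagonalizable over $\R$, the Zariski closure of
$\langle\exp(t_jZ_j)\rangle$ contains $\exp(\R Z_j)$. So the two elements
generate a Zariski dense subgroup.
\end{proof}

For $j=0,1$ put $x_{j+2}=x_j\inv$, $X_{j+2}=X_jJ$, $t_{j+2}=t_j$ and
$\lambda_{j+2}=-w_0\lambda_j$. We now read these subscripts modulo $4$. With
$D_j=\exp(t_j\lambda_j)$, we have $x_j=X_jD_jX_j\inv$, $X_j\to R^j$ and
$\lambda_j\to\lambda$ for all four values of $j$. Set
\[
c_j=x_jx_{j+1}x_{j+2}x_{j+3}.
\]
Then $c_j=x_jc_{j+1}x_j\inv$, and $c_0$ is the commutator $[x_0,x_1]$. The next
lemma locates the flats of the $c_j$.

\begin{lemma}\label{frames}
Eventually there are elements $E_j\in G$, with $E_j\to R^jU$, such that:
\begin{itemize}
\item[(a)] $x_jE_{j+1}=E_j\Delta_j$, where $\Delta_j\in A$ and
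$\log\Delta_j-t_j\lambda_j$ stays bounded;
\item[(b)] $X_j\inv E_j$ and $X_j\inv E_{j+1}$ both lie in $\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
The four flags $\xi_j=R^jo$ are pairwise opposite, because $PSL(2,\R)$ is
$2$-transitive on its orbit through $o$. Let $B_j$ be a small closed ball about
$\xi_j$. In exponential coordinates on $N^-o$, the element $D_j$ acts by a
diagonal linear map which tends to zero. So for $i\ne j+2$ the sets $x_jB_i$
shrink to $\xi_j$, and the Lipschitz constant of $x_j$ on $B_i$ tends to zero.

It follows that $c_j$ is eventually a contraction of $B_j$. It has a unique
fixed point $c_j^+$ there, and $c_j^+\to\xi_j$. Likewise
$c_j\inv=x_{j+1}x_jx_{j-1}x_{j-2}$ has a unique fixed point $c_j^-$ in
$B_{j+1}$, and $c_j^-\to\xi_{j+1}$. The flag $x_jc_{j+1}^+$ lies in $B_j$ and is
fixed by $c_j$, so it equals $c_j^+$. The flag $x_j\inv c_j^-$ lies in $B_{j+2}$
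and is fixed by $c_{j+1}$, so it equals $c_{j+1}^-$.

The element $R^jU$ sends $(o,Jo)$ to $(\xi_j,\xi_{j+1})$. We may therefore
choose $E_j\to R^jU$ sending $(o,Jo)$ to $(c_j^+,c_j^-)$. Then
$\Delta_j=E_j\inv x_jE_{j+1}$ fixes $o$ and $Jo$, so it lies in $MA$.

We have $X_j\inv E_j\to U$ and $X_j\inv E_{j+1}\to RU$, and
$RU=L\operatorname{diag}(1/\sqrt2,\sqrt2)$. So these elements eventually have
Gauss decompositions
\[
X_j\inv E_j=l\,a\,u,\qquad X_j\inv E_{j+1}=l'a'u',
\]
where $a,a'$ lie in $A$ and are bounded, $u\to U$ and $l'\to L$. The equation
$D_jX_j\inv E_{j+1}=X_j\inv E_j\Delta_j$ becomes
\[
(D_jl'D_j\inv)\,(D_ja')\,u'=l\,(a\Delta_j)\,(\Delta_j\inv u\Delta_j).
\]
By uniqueness of the decomposition,
\[
\Delta_j=a\inv D_ja',\qquad l=D_jl'D_j\inv,\qquad u'=\Delta_j\inv u\Delta_j .
\]
The first equality gives (a). The other two give (b), since eventually
$u\in\cU$ and $l'\in\cU^*$.
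\end{proof}

For $g\in PSL(2,\R)$, let $I(g)\subset\R P^1=\R/\pi\Z$ be the closed arc of lines
through non-negative combinations of the columns of $g$. Then $I(gJ)$ is the
closure of the complement of $I(g)$. If $I(g)$ and $I(g')$ are disjoint, then
$(gJ)\inv g'$ has a positive $2\times2$ matrix, and so Lemma \ref{pos}(b) gives
\begin{equation}\label{arcs}
(gJ)\inv g'\in\T .
\end{equation}
We have $I(R^jU)=[j\pi/4,(j+1)\pi/4]$. Let $Q\in PSL(2,\R)$ have columns of
equal length at angles $-\pi/12$ and $\pi/12$, and put $Q_i=R^iQ$. Then $I(Q_i)$
is the arc of radius $\pi/12$ about $i\pi/4$.

\begin{lemma}\label{list}
Eventually all of the following elements lie in $\T$:
\begin{itemize}
\item[(1)] $(Q_iJ)\inv Q_{k}$, for $i\ne k$;
\item[(2)] $(E_jJ)\inv Q_i$ and $(Q_iJ)\inv E_j$, for $i\notin\{j,j+1\}$;
\item[(3)] $Q_i\inv x_iQ_{i+2}J$;
\item[(4)] $(E_jJ)\inv E_{k}$, for $j\ne k$.
\end{itemize}
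\end{lemma}

\begin{proof}
Parts (1) and (2), and the case $k=j+2$ of (4), follow from (\ref{arcs}), because
$E_j\to R^jU$ and $\T$ is open.

The element in (3) is $(Q_i\inv X_i)\,D_i\,(X_i\inv Q_{i+2}J)$. Its outer factors
tend to $Q\inv$ and $JQJ=(Q\inv)^*$. After division by its first entry, the
matrix of $D_i$ tends to the coordinate projection onto $\R v_\omega$. So, up to
scale, the matrix in (3) tends to the product of the first column of $Q\inv$ and
the first row of $(Q\inv)^*$. A $2\times2$ computation shows that
$Q\inv\in LAN^+$, and hence $(Q\inv)^*\in N^-AU$. The limit is therefore
positive, by (iii).

There remain the cases $k=j\pm1$ of (4). Here the limiting arcs touch, so
openness is not enough. Since $X_{j+3}=X_{j+1}J$, we have
\[
(E_jJ)\inv E_{j+1}=(X_{j+3}\inv E_j)^*\,(X_{j+1}\inv E_{j+1}).
\]
By Lemma \ref{frames}(b), this lies in $\cS\cS$. Applying $*$ shows that
$(E_{j+1}J)\inv E_j$ lies in $\cS\cS$ too, and $\cS\cS\subset\T$.
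\end{proof}

Put $x=x_0$, $y=x_1$, $c=c_0$ and $E=E_0$. By Lemma \ref{frames}(a),
\[
E\inv cE=\Delta_0\Delta_1\Delta_2\Delta_3=\exp\lambda_c
\]
for some $\lambda_c\in\fa$, and $\lambda_c/(2t_0+2t_1)\to\lambda$. We now fix a
term of the sequence for which Lemmas \ref{frames} and \ref{list} hold,
$\lambda_c\in\fa^+$, and $(\lambda_c,\beta)$ is admissible. Let $F$ be the free
group on the letters $x$ and $y$. We use the same notation for a word in $F$ and
for its value in $\Gamma$.

\begin{lemma}\label{block}
There is a constant $C\ge1$ with the following property. Every
$h\in F\setminus\langle c\rangle$ can be written as $c^ph'c^q$, where some real
multiple $H$ of the matrix of $E\inv h'E$ has all entries at most $C$ in absolute
value and satisfies $H_{\mu\nu}\ge1$ for all $\mu,\nu\in O$.
\end{lemma}

\begin{proof}
Define $g_m\in F$, for $m\in\Z$, by $g_0=1$ and $g_{m+1}=g_mx_m$. Then
$g_{m+4}=cg_m$ and $g_{m-1}=g_mx_{m+1}$. Choose $m$ and $m'$ to minimize the
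length of $w=g_m\inv hg_{m'}$. Write $m=4p+j$ and $m'=-4q+k$, with
$0\le j,k\le3$. Then $h=c^ph'c^q$, where $h'=g_jwg_k\inv$. By Lemma
\ref{frames}(a) we have $g_jE_j=Ea_j$, where
$a_j=\Delta_0\cdots\Delta_{j-1}\in A$. Thus
\begin{equation}\label{hprime}
E\inv h'E=a_j\,J\,T\,a_k\inv,\qquad\text{where}\quad T=(E_jJ)\inv wE_k .
\end{equation}
We claim that $T\in\T$, and that the ratio of any two entries of $T$ is bounded
independently of $h$.

If $w=1$, then $j\ne k$, since $h\notin\langle c\rangle$. So $T$ is one of the
finitely many elements in Lemma \ref{list}(4).

Otherwise, let $w=x_{i_1}\cdots x_{i_r}$ be reduced, so that $i_{n+1}\ne i_n+2$.
Minimality of $w$ gives $i_1\notin\{j,j+1\}$ and $i_r+2\notin\{k,k+1\}$. We write
$T$ as the telescoping product
\[
\big[(E_jJ)\inv Q_{i_1}\big]\big[Q_{i_1}\inv x_{i_1}Q_{i_1+2}J\big]
\big[(Q_{i_1+2}J)\inv Q_{i_2}\big]\cdots
\big[Q_{i_r}\inv x_{i_r}Q_{i_r+2}J\big]\big[(Q_{i_r+2}J)\inv E_k\big].
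\]
Every bracket lies in $\T$, by Lemma \ref{list}. So $T=\pm T_1T'T_2$, where the
three matrices are positive and $T_1,T_2$ come from a fixed finite set. Each
entry of $T_1T'T_2$ lies between two fixed positive multiples of the sum of the
entries of $T'$. This proves the claim.

The lemma now follows from (\ref{hprime}) and Lemma \ref{pos}(c), since the
$a_j$ are four fixed diagonal matrices with positive diagonal entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The centralizer of $c$ in $G$ is $EMAE\inv$. By Theorem \ref{selberg},
$E\inv\Gamma E\cap A$ is a lattice in $A$, so its logarithm meets every non-empty
open cone in $\fa$. The $\beta'$ for which $(\lambda_c,\beta')$ is admissible
form such a cone. Hence there is $b_0\in\Gamma$ with $E\inv b_0E=\exp\beta_0$ and
$(\lambda_c,\beta_0)$ admissible. Let $\kappa$ be the constant in (\ref{gap}) for
this pair. Choose a positive integer $m$ with
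\[
e^{\kappa m}\ge 8C^2\dim V,
\]
and put $b=b_0^m$. Since $b$ commutes with $c$, we obtain a homomorphism
$K\to\Gamma$. We must show that it is injective.

For $v\in V$, let $\sigma(v)$ be the sum of the coordinates indexed by $O$, and
let $\sigma'(v)$ be the sum of the absolute values of the other coordinates. Our
ping-pong set is the cone
\[
\Omega=\{\,v\ne0 \mid v_\mu\ge0\text{ for all }\mu\in O,\ \
\sigma'(v)\le\sigma(v)/2C\,\}.
\]
Let $v\in\Omega$, and let $H$ be a matrix as in Lemma \ref{block}. The
coordinates of $Hv$ indexed by $O$ are at least
$\sigma(v)-C\sigma'(v)\ge\sigma(v)/2>0$. All coordinates of $Hv$ have absolute
value at most $2C\sigma(v)$.

Now let $D$ be the diagonal matrix of $E\inv c^pb^qE$, where $q\ne0$, and let $d$
be its largest entry. By (\ref{gap}), this entry is indexed by a weight in $O$,
and the diagonal entries outside $O$ are at most $e^{-\kappa m}d$. Therefore
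\[
\sigma(DHv)\ge \frac{d\,\sigma(v)}2,\qquad
\sigma'(DHv)\le 2C(\dim V)\,e^{-\kappa m}d\,\sigma(v)\le\frac{d\,\sigma(v)}{4C}.
\]
So $DHv$ lies in $\Omega$, and all its coordinates indexed by $O$ are positive.

The group $K$ is the amalgamated product of $F$ and
$\langle c,b\rangle\cong\Z^2$ over $\langle c\rangle$. A non-trivial element of
$K$ is thus conjugate to one of three kinds of element. In each case we check
that its matrix, after conjugation by $E$, is not scalar. Note that $O$ contains
both $\omega$ and $w_0\omega$, as these maximize $\lambda$ and $-\lambda$.
\begin{itemize}
\item An element $c^pb^q\ne1$ is not scalar, by (\ref{gap}).
\item An element of $F\setminus\langle c\rangle$ has a non-zero entry in position
$(w_0\omega,\omega)$, by Lemma \ref{block}.
\item Consider a product $d_1h_1\cdots d_rh_r$ with $r\ge1$,
$d_i\in\langle c,b\rangle\setminus\langle c\rangle$ and
$h_i\in F\setminus\langle c\rangle$. Apply Lemma \ref{block} to each $h_i$, and
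absorb the powers of $c$ into the neighboring $d_i$, conjugating to move the last
one to the front. The resulting matrix is a non-zero multiple of a product of $r$
matrices of the form $DH$ above. Since $v_\omega\in\Omega$, it sends $v_\omega$
to a vector whose coordinate at $w_0\omega$ is non-zero.
\end{itemize}
Hence $K\to\Gamma$ is injective. Zariski density was arranged in Lemma
\ref{gens}.
\end{proof}

\section{Finding Admissible Pairs}\label{pairs}

The hypothesis of Theorem \ref{criterion} does not involve the lattice, so it
remains to solve a problem about root systems.

\begin{thm}\label{exist}
If $\g$ has rank at least three, then some positive module has an admissible pair
$(\lambda,\beta)$ with $\lambda\in\fa^+$ and $-w_0\lambda=\lambda$.
\end{thm}

The standard representations of the classical algebras satisfy (i) in their usual
weight bases, and so does the exterior square $\wedge^2\R^n$ of
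$\mathfrak{sl}_n$. These are irreducible, so they are positive modules.

\subsection{The Model Group}

Let $\g=\mathfrak{sl}(n,\R)$, and let $\eps_1,\dots,\eps_n$ be the weights of
$\R^n$. We take $\lambda=\rho^\vee$ and write
$p_i=(\eps_i(\lambda),\eps_i(\beta))$. The first coordinates of the $p_i$ are
strictly decreasing. We may choose the second coordinates freely, because making
their sum zero only translates the picture.

Suppose first that $n\ge5$ is odd, and let $V=\R^n$. The weight $\eps_i$ has
depth $i-1$. Put $p_1$ and $p_n$ at height $0$, put $p_3$ at height $1$, and put
all other points at a small positive height. The convex hull is the triangle
$p_1p_3p_n$, and the other points are in its interior. Since $1$, $3$ and $n$ are
odd, the pair is admissible.

For even $n$ we use the following observation.

\begin{lemma}\label{polygon}
Let $\phi$ be a non-zero linear function on the plane. If two distinct vertices
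$p,p'$ of a convex polygon maximize $\phi(p)+\phi(p')$ among such pairs, then
they are adjacent.
\end{lemma}

\begin{proof}
Otherwise the diagonal $pp'$ crosses another diagonal $qq'$ at a point interior
to both. By maximality, $\phi(q)$ and $\phi(q')$ are at most
$\min(\phi(p),\phi(p'))$. Evaluating at the crossing point shows that all four
values are equal. This is impossible, as the four points are not collinear.
\end{proof}

Now suppose that $n\ge4$ is even, and let $V=\wedge^2\R^n$. The weight
$\eps_i+\eps_j$ has depth $i+j-3$, so it lies in $O$ exactly when $i$ and $j$
have opposite parity. Put the points $p_i$ on a parabola. They are then the
vertices of a convex polygon, in the cyclic order $1,2,\dots,n$. Adjacent
vertices have indices of opposite parity because $n$ is even. By Lemma
\ref{polygon}, the pair is admissible.

\subsection{Other Groups}

\paragraph{Types $B_m$ and $D_m$, $m\ge3$.}
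Let $V$ be the standard representation. Its weights are
$\pm\eps_1,\dots,\pm\eps_m$, together with $0$ in type $B_m$. The weight $\eps_i$
has depth $i-1$. The weight $-\eps_i$ has depth $2m+1-i$ in type $B_m$, and
$2m-1-i$ in type $D_m$. So $\pm\eps_1$ and $\pm\eps_3$ lie in $O$. Take
$\lambda=\rho^\vee$, and let $\eps_3(\beta)=1$ and $\eps_i(\beta)=0$ for $i\ne3$.
These four weights are then the vertices of a parallelogram. All other weights
lie in the interior of its horizontal diagonal, so the pair is admissible.

\paragraph{Type $C_m$, $m\ge3$.}
Put $n=2m$, and number the weights of $\R^n$ so that $\eps_{n+1-i}=-\eps_i$. Let
$V=\wedge^2\R^n$. This module is reducible, but it inherits (i)--(iii) from
$\mathfrak{sl}_n$, since the $e_i$ and $f_i$ are sums of standard generators of
$\mathfrak{sl}_n$ and every standard generator occurs. The weight $\eps_i+\eps_j$
lies in $O$ if $i$ and $j$ have opposite parity and $i+j\ne n+1$.

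Define $p_i$ as before, so that $p_{n+1-i}=-p_i$. Choose $\lambda\in\fa^+$ and
$\beta$ with
\[
p_1=(3,0),\qquad p_2=(2,2),\qquad p_3=(1,2),
\]
and with $p_4,\dots,p_m$ very close to the origin. Here $-w_0$ is the identity.
The points $\pm p_1,\pm p_2,\pm p_3$ form a convex hexagon, whose indices in
cyclic order are $1,2,3,n,n-1,n-2$. These alternate in parity.

A linear function of norm one is positive on at least two vertices of the
hexagon. By compactness, its second largest value on the vertices is bounded away
from zero. So a maximizing pair of points consists of two vertices of the
hexagon, and they are adjacent by Lemma \ref{polygon}. The pair
$(\lambda,\beta)$ is therefore admissible.

\paragraph{Types $F_4$, $E_6$, $E_7$ and $E_8$.}
Let $V$ be the adjoint representation. It satisfies (i) in Lusztig's canonical
basis; the matrices are written out in \cite{Geck}. Let $\theta$ be the highest
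root. Exactly one simple root $\alpha$ is not orthogonal to $\theta$, and
$\alpha$ has exactly one neighbor $\alpha'$ in the Dynkin diagram. The roots
orthogonal to $\theta$ form an irreducible system, whose highest root we call
$\gamma$. In the numbering of \cite{Bou}, the data are as follows.

\begin{center}
\begin{tabular}{c|ccccc}
Type & $\alpha$ & $\alpha'$ & $\theta^\perp$ & Height of $\theta$ & Height of $\gamma$\\
\hline
$F_4$ & $\alpha_1$ & $\alpha_2$ & $C_3$ & 11 & 5\\
$E_6$ & $\alpha_2$ & $\alpha_4$ & $A_5$ & 11 & 5\\
$E_7$ & $\alpha_1$ & $\alpha_3$ & $D_6$ & 17 & 9\\
$E_8$ & $\alpha_8$ & $\alpha_7$ & $E_7$ & 29 & 17
\end{tabular}
\end{center}

In each case $\theta,\gamma,\alpha,\alpha'$ are long roots, and
\[
\alpha(\theta^\vee)=1,\qquad \alpha(\gamma^\vee)=-1,\qquad
\alpha'(\theta^\vee)=\alpha'(\gamma^\vee)=0 .
\]
Since $\theta$ has odd height, $O$ is the set of long roots of odd height.

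First plot the weights using $(\theta^\vee,\gamma^\vee)$. The roots $\pm\theta$
and $\pm\gamma$ go to the vertices $(\pm2,0)$ and $(0,\pm2)$ of a square. Every
other weight goes to a point of $\{-1,0,1\}^2$. Let $\Psi$ be the set of roots
which go to $(1,1)$. Reflecting in $\gamma$ shows that $\Psi-\gamma$ is the set
of roots which go to $(1,-1)$.

The set $\Psi$ contains the long roots $\delta=\theta-\alpha$ and
$\delta'=\theta-\alpha-\alpha'$, and $\delta$ is its unique element of greatest
height. The roots $\delta'$ and $\delta-\gamma$ are long and have odd height. We
perturb the picture so that they become vertices. Put
$\beta'=\frac14\delta'^\vee-\rho^\vee$, and for small $\eta>0$ put
\[
\lambda=\theta^\vee+\eta\rho^\vee,\qquad \beta=\gamma^\vee+\eta\beta' .
\]
Then $\lambda\in\fa^+$ and $-w_0\lambda=\lambda$. On $\Psi$, the function
$\rho^\vee+\beta'=\frac14\delta'^\vee$ has its unique maximum at $\delta'$. On
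$\Psi-\gamma$, the function $\rho^\vee-\beta'=2\rho^\vee-\frac14\delta'^\vee$ has
its unique maximum at $\delta-\gamma$. To see this, note that $2\rho^\vee$ is
larger there by at least $2$, while $\frac14\delta'^\vee$ varies by at most $1$
over all roots.

Suppose that $(\lambda,\beta)$ fails to be admissible for a sequence $\eta\to0$.
Passing to a subsequence, we find a fixed weight $\mu\notin O$ which maximizes
$s\lambda+t\beta$ for a convergent sequence of unit vectors $(s,t)$. In the
limit, $\mu$ must go to the boundary of the square. It does not go to a vertex,
since $\pm\theta,\pm\gamma\in O$. So it goes to the midpoint of a side, and
$(s,t)$ tends to the outer normal of that side.

After changing all signs if necessary, either $\mu\in\Psi$ and
$(s,t)\to(1,1)/\sqrt2$, or $\mu\in\Psi-\gamma$ and $(s,t)\to(1,-1)/\sqrt2$. Both
$\theta^\vee$ and $\gamma^\vee$ are constant on each of these two sets. Hence
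$\mu$ maximizes $s\rho^\vee+t\beta'$ on the set which contains it. Taking the
limit gives $\mu=\delta'$ or $\mu=\delta-\gamma$. Both lie in $O$, which is a
contradiction. This completes the proof of Theorem \ref{exist}. \hfill$\Box$

\medskip

The assumption on the rank cannot be removed from Theorem \ref{exist}. An
admissible pair is linearly independent, so in rank two it would span $\fa$.
Choose a simple root $\alpha_i$ with $\omega(h_i)>0$, and a non-zero dominant
$\zeta\in\fa$ with $\alpha_i(\zeta)=0$. Then the weight $\omega-\alpha_i$, which
has depth one, maximizes $\zeta$. Our method therefore leaves the following
question unanswered.

\begin{qst}
Does every uniform lattice in $SL(3,\R)$ contain a closed hyperbolic surface
group?
\end{qst}

\section{Lattices}\label{lat}

\begin{proof}[Proof of Theorem \ref{embed}]
By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index. This
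subgroup maps injectively onto a uniform lattice in the quotient of $G$ by its
finite center. Apply Theorems \ref{criterion} and \ref{exist} to that lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the normal form theorem for $K=F*_{\langle c\rangle}\Z^2$, the subgroups $F$
and $bFb\inv$ generate their amalgamated product over $\langle c\rangle$. This
is the group
\[
\langle\, x,y,x',y'\mid [x,y]=[x',y']\,\rangle\cong\pi_1(\Sigma_2).
\]
Its image in $\Gamma$ contains $\langle x,y\rangle$, so it is Zariski dense. It
has a finite index subgroup isomorphic to $\pi_1(\Sigma_g)$ for each $g\ge2$, and
these subgroups are also Zariski dense.

Now suppose that we have finitely many such subgroups of genus $g$. Since
$\Gamma$ is residually finite, it has a normal subgroup $\Gamma'$ of finite index
which contains none of them. Applying the construction to $\Gamma'$ produces a
new conjugacy class.
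\end{proof}

\begin{proof}[Proof of Theorem \ref{products}]
Let $\Gamma$ be the lattice, and let $\bar\Gamma$ be its projection to $G$.
Section \ref{crit} used the lattice hypothesis at only two points, and we check
both for $\bar\Gamma$.

The first is Lemma \ref{gens}. The map $(X,\zeta)\mapsto\exp(\Ad(X)\zeta)$ is open
on $G\times\fa^+$, and $\bar\Gamma$ is dense. So the quadruple in that proof can
be chosen with $\exp Z_j\in\bar\Gamma$, and we may take any large integers $t_j$.

The second is the choice of $b_0$. Lift $x$ and $y$ to $\Gamma$, and let
$\tilde c$ be the commutator of the lifts. By Theorem \ref{selberg}, the
centralizer of $\tilde c$ in $\Gamma$ projects to a cocompact subgroup of
$EMAE\inv$. Its intersection with $EAE\inv$ is again cocompact, so the
corresponding subgroup of $\fa$ meets every non-empty open cone. We can therefore
choose $b_0$ with a lift in $\Gamma$ which commutes with $\tilde c$.

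The lifts define a homomorphism $K\to\Gamma$. Its projection to $G$ is injective
by the proof of Theorem \ref{criterion}, so it is itself injective.
\end{proof}

\end{document}
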